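\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\CFL}{\mathcal{CFL}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\ts}{\mathbf{t}}
\newcommand{\ws}{\mathbf{w}}
\newcommand{\zs}{\mathbf{z}}
\newcommand{\mst}{\mu_{\mathrm{st}}}
\newcommand{\msing}{\mu_{\mathrm{Sing}}}
\newcommand{\mcob}{\mu_{\mathrm{Cob}}}
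\newcommand{\mmel}{\mu_{\mathrm{Mel}}}
\newcommand{\mfus}{\mu_{\mathrm{fus}}}
\newcommand{\mtop}{\mu_{\mathrm{top}}}
\DeclareMathOperator{\Surf}{Surf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Int}{int}

\title{Fusion distance bounds from link Floer homology and signatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Juh\'asz and Zemke used link Floer homology to bound the genus that must be reached by any sequence of stabilizations and destabilizations between two surfaces in the 4-ball. We extend their bounds to sequences in which a surface may be tubed to any closed surface in its complement. The new bounds hold in every genus, are sharp for slice disks, and apply to Melvin's $g$-cobordisms.

Using von Neumann signatures, we then find pairs of slice disks whose distance is exactly $n$ in both the smooth and the locally flat category. The same method shows that twist-spun and roll-spun slice disks can be arbitrarily far apart, which disproves a conjecture of Juh\'asz and Zemke. Finally, we observe that the 2-twist-spun trefoil is not $0$-cobordant to the unknot, answering Problem~1.105~(B) of Kirby's list.
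\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two surfaces in $B^4$ with the same boundary become isotopic once enough tubes are added to each; see Baykur and Sunukjian~\cite{BS} and \cite[Proposition~2.13]{JZ}. Miller and Powell~\cite{MP} showed with Alexander modules that many tubes may be needed. It is harder to show that many tubes must be present \emph{at the same time}. For instance, their disks for $\#^n 9_{46}$ can be changed into each other one summand at a time, through surfaces of genus at most one.

Juh\'asz and Zemke~\cite{JZ} obtained bounds of the second kind from link Floer homology, and Guth~\cite{Gu} applied these to exotic disks. In this paper, we strengthen the bounds, and we give a second method that works for locally flat surfaces.

All manifolds are oriented. They are smooth, except in Sections~\ref{sec:sig} and~\ref{sec:ex}.

\subsection{Distances between surfaces bounding a knot}

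Let $\Surf(K)$ be the set of isotopy classes of connected, properly embedded surfaces in $B^4$ bounding the knot $K$. Three distances on it are studied in~\cite{JZ}, each of which minimizes the largest complexity met along a path.
\begin{itemize}
\item For $\mst$, a path is a sequence of stabilizations and destabilizations, and the complexity is the genus.
\item For $\msing$, a path is a generic regular homotopy, and the complexity is the genus plus half the number of double points.
\item For $\mcob$, a path is a cobordism in $I\times B^4$ whose projection to $I$ is Morse, and the complexity of a regular level is the sum of the genera of its components.
\end{itemize}
In Melvin's original notion of a \emph{$g$-cobordism}~\cite{Me}, each component of a level has genus at most $g$, but the sum is unrestricted. Let $\mmel\le\mcob$ be the corresponding distance. The bound on $\mcob$ in~\cite{JZ} obstructs $g$-cobordisms only when $g=0$.

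A \emph{fusion} of $S$ is obtained by tubing $S$ to a closed, connected surface in its complement, which may be knotted, and linked with $S$. The \emph{fusion distance} $\mfus$ is defined like $\mst$, with fusions in place of stabilizations. We show in Section~\ref{sec:fusion} that
\begin{equation}\label{eq:compare}
\mfus\le\min\{\mst,\mmel,\mcob\}.
\end{equation}

\subsection{Lower bounds from link Floer homology}

Let $\cR=\F_2[U,V]$, and let $\cH(K)$ be the homology of the knot Floer complex $\CFL^-(K)$ over $\cR$. A surface $S$ determines classes $\ts_{S,\zs}$ and $\ts_{S,\ws}$ in $\cH(K)$. From these, Juh\'asz and Zemke extract invariants $\tau$, $\nu$, $V_k$, and $\kappa$ of a pair of surfaces.

\begin{thm}\label{thm:main}
Let $S$, $S'\in\Surf(K)$ have genera $g$ and $g'$, and put $d=\mfus(S,S')$. For $0\le i\le d-\max\{g,g'\}$,
\begin{equation}\label{eq:main}
U^iV^{d-g-i}\,\ts_{S,\zs}=U^iV^{d-g'-i}\,\ts_{S',\zs}
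\quad\text{and}\quad
V^iU^{d-g-i}\,\ts_{S,\ws}=V^iU^{d-g'-i}\,\ts_{S',\ws}.
\end{equation}
Consequently, $\tau(S,S')\le\nu(S,S')\le d$. If $g=g'$, then
\[
V_k(S,S')\le\left\lceil\frac{d-k}{2}\right\rceil\quad\text{for } g\le k\le d,
\]
and if $g=g'>0$, then $\kappa(S,S')\le d$.
\end{thm}

By~\eqref{eq:compare}, all four invariants therefore bound each of $\mst$, $\mcob$, and $\mmel$. In \cite[Theorem~1.1]{JZ}, the invariants $V_k$ bound $\mst$ only for disks. There, $\kappa$ is shown to bound only $\msing$, and the only bound on $\mcob$ comes from $\tau$, again for disks \cite[Theorems~6.9 and~11.2]{JZ}. We do not change the bounds on $\msing$ or on the $M$-distance of that paper. For slice disks, Theorem~\ref{thm:main} is optimal:

\begin{thm}\label{thm:sharp}
For every $n\ge1$, there are slice disks $D_1$ and $D_2$ of a knot such that $\mfus$, $\mmel$, $\mcob$, and $\mst$ all equal $n$, and the annihilator of $\ts_{D_1}-\ts_{D_2}$ is exactly $(U,V)^n$. For this pair, $\tau=\nu=n$ and $V_k=\lceil(n-k)/2\rceil$ for $0\le k\le n$.
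\end{thm}

Guth~\cite{Gu} constructed topologically isotopic slice disks with arbitrarily large $\tau$. Hence, we obtain the following strengthening of \cite[Corollary~1.4]{JZ}.

\begin{cor}
For every $g$, there are topologically isotopic slice disks that are not $g$-cobordant in the sense of Melvin.
\end{cor}

\subsection{Families with large topological distance}

Floer homology gives no information about locally flat surfaces. In Section~\ref{sec:sig}, we define a distance
\[
\mtop\le\min\{\mfus,\msing\}
\]
that allows stabilizations, fusions, and finger moves of locally flat surfaces, in any order.

\begin{thm}\label{thm:top}
For every $n\ge1$, there is a knot of genus $n$ with smooth slice disks $D$ and $D'$ such that $\mtop$, $\mfus$, $\mmel$, $\mcob$, and $\mst$ all equal $n$. The disks are joined by an $n$-cobordism diffeomorphic to $I\times D^2$.
\end{thm}

We know of no earlier proof that any of these distances is unbounded in the locally flat category. The idea is to follow the kernel of the map from the Alexander module of the knot to that of the surface. In general, this kernel can drift in small steps. We choose the knot so that, for surfaces of genus less than $n$, signatures forbid all the intermediate kernels. The kernels were used by Miller and Powell~\cite{MP}. The use of signatures and satellite operations to constrain surfaces of small genus goes back to Gilmer~\cite{Gi} and, in the $L^2$ setting, to Cha~\cite{Ch08}.

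\subsection{Twist-spun and roll-spun disks}

Let $D_{K,\mathrm{id}}$, $D_{K,t}$, and $D_{K,r}$ be the spun, 1-twist-spun, and 1-roll-spun slice disks of $-K\#K$. It is conjectured in \cite[Conjecture~2.22]{JZ} that $\mst(D_{K,r},D_{K,t})\le1$.

\begin{thm}\label{thm:spun}
For every $n$, there is a knot $K$ such that
\[
\min\{\mst(D_{K,\varphi},D_{K,t}),\,\msing(D_{K,\varphi},D_{K,t})\}\ge n\quad\text{for }\varphi\in\{\mathrm{id},r\}.
\]
This remains true if locally flat surfaces are allowed.
\end{thm}

This also contradicts the upper bound of two in \cite[Proposition~2.21]{JZ}. We locate the discrepancy in Remark~\ref{rem:error}. No result that we quote depends on that proposition.

\subsection{Cobordisms of 2-knots}

Problem~1.105 of~\cite{Ki} asks (A) whether every 2-knot is $0$-concordant to the unknot, and (B) whether every 2-knot is $0$-cobordant to it. Part (A) was settled by Sunukjian~\cite{Su}; see also Dai--Miller~\cite{DM} and Joseph~\cite{Jo}. Juh\'asz and Zemke answered the analogue of (B) for slice disks. The original question has an elementary answer.

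\begin{thm}\label{thm:kirby}
The 2-twist spins of $T_{2,p}$, for $p$ an odd prime, freely generate a commutative submonoid of the monoid of 2-knots modulo $0$-cobordism. In particular, none of them is $0$-cobordant to the unknot.
\end{thm}

The proof is close to Joseph's argument for $0$-concordance, which uses the same examples, and to Ogasa's for ribbon moves~\cite{Og}. Kuhrman's recent tubing theorem for the Miyazawa invariant~\cite{Ku}, which he applies to $0$-concordance, appears to give a second obstruction. We have not been able to prove the analogue of Theorem~\ref{thm:top} for 2-knots.

\begin{question}
Given $g\ge1$, is there a 2-knot that is not $g$-cobordant to the unknot?
\end{question}

\section{The fusion distance of a pair of surfaces}\label{sec:fusion}

In this section, we define $\mfus$ and prove~\eqref{eq:compare}. Suppose that a 4-ball $B\subset\Int B^4$ meets $S$ in \emph{trivial} disks $D_1,\dots,D_m$, meaning that they can be isotoped simultaneously into $\partial B$ relative to their boundaries. Following \cite[Definition~2.8]{JZ}, a \emph{stabilization} of $S$ replaces these disks by any connected surface in $B$ with the same oriented boundary. Adding a tube is a special case.

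\begin{define}
Let $S\in\Surf(K)$, and let $T\subset\Int B^4\setminus S$ be a closed, connected surface. A \emph{fusion} of $S$ with $T$ is the result of oriented surgery on $S\cup T$ along an embedded 3-dimensional 1-handle from $S$ to $T$. It has genus $g(S)+g(T)$.

The \emph{fusion distance} $\mfus(S,S')$ is the minimum of $\max_kg(S_k)$ over sequences $S=S_1,\dots,S_\ell=S'$ in $\Surf(K)$ such that, of any two consecutive terms, one is a fusion of the other.
\end{define}

\begin{lem}\label{lem:stab}
Every stabilization $S'$ of $S$ is isotopic to a fusion of $S$. Hence $\mfus\le\mst$.
\end{lem}

\begin{proof}
Choose disjoint 3-balls $C_i\subset B$, where $C_i$ is bounded by $D_i$ and a disk in $\partial B$. Choose also a disk $\widehat D\subset\Int S$ that contains every $D_i$ in its interior. The normal field along $\bigcup D_i$ that points into $\bigcup C_i$ extends to a nowhere zero normal field on $\widehat D$. Thicken $\widehat D$ in this direction, and add the balls $C_i$, extended slightly beyond $\partial B$. This gives a 3-ball $C$ with $C\cap S=\widehat D$ and $\partial C=\widehat D\cup D^+$, where the disk $D^+$ misses $B$.

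A thin collar of $D^+$ in $C$ is a 2-handle attached to $S'$. Compressing $S'$ along it produces a closed, connected surface together with $(S\setminus\widehat D)\cup D^+$. The latter is isotopic to $S$ across $C$, and the inverse of the compression is a fusion.
\end{proof}

Consider a cobordism in $I\times B^4$ that is a product along $K$ and whose projection to $I$ is Morse. At a critical point of index $0$ or $3$, the level gains or loses a split unknotted sphere. At one of index $1$ or $2$, it gains a tube or is compressed. If several critical points share a level, we treat those of index $2$ and $3$ first. Each intermediate surface then arises from an adjacent regular level by compressions and deletions, so this creates no component of larger genus.

\begin{lem}\label{lem:melvin}
Suppose that, in every regular level of a cobordism from $S$ to $S'$, the component containing $K$ has genus at most $g$. Then $\mfus(S,S')\le g$. Hence $\mfus\le\mmel$.
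\end{lem}

\begin{proof}
We follow the component containing $K$ and forget the others. It changes only by an isotopy at a critical point of index $0$ or $3$, or when a tube is attached to closed components. A tube with one foot on it is a fusion, and so is a tube with both feet on it, by Lemma~\ref{lem:stab}. Critical points of index $2$ give the inverse operations.
\end{proof}

\section{Properties of the link Floer TQFT}\label{sec:background}

In this section, we list the results on decorated link cobordism maps that we need. We use freely their isotopy invariance, the composition law, and the bypass relation; see~\cite{Z1} and \cite[Section~3]{JZ}.

\subsection{Surfaces in the 4-ball}

Put two basepoints on $K$. A dividing set $\cA$ on $S\in\Surf(K)$ separates $S$ into regions $S_\ws$ and $S_\zs$, and gives a class
\[
[S,\cA]:=F_{B^4,(S,\cA)}(1)\in\cH(K).
\]
If $\cA$ is a single arc, its \emph{type} is $(g(S_\ws),g(S_\zs))$. The classes $\ts_{S,\zs}$ and $\ts_{S,\ws}$ come from the arcs of types $(0,g(S))$ and $(g(S),0)$. For a disk $D$, both are denoted $\ts_D$.

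Let $d\ge g(S)$. We call $S$ \emph{$d$-independent} if the following holds whenever $i+j\ge d-g(S)$: the class $U^iV^j[S,\cA]$ vanishes when $\cA$ is disconnected, and depends only on $(i+a,j+b)$ when $\cA$ is an arc of type $(a,b)$. This is the condition $\mathcal I(S)\le d$ of \cite[Definition~5.6]{JZ}.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Let $S''$ be the connected sum of $S$ with an unknotted closed surface, taken at a point of $\cA$. Extend $\cA$ to $\cA''$ by an arc that leaves genus $h_1$ of the new summand on the $\ws$ side and genus $h_2$ on the $\zs$ side. Then $[S'',\cA'']=U^{h_1}V^{h_2}[S,\cA]$ \cite[Lemma~5.4]{JZ}.
\item\label{F2} If $S$ is $d$-independent, then so is every stabilization of $S$ of genus at most $d$ \cite[Proposition~5.8]{JZ}.
\item\label{F3} Every $S$ is $(g(S)+1)$-independent; see \cite[Section~5]{JZ2} and \cite[footnote~1]{JZ}.
\end{enumerate}

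\subsection{Homology actions and unknotted ends}

We write $A_\gamma$ for the action of $\gamma\in H_1(Y)$ on the Floer homology of $Y$, or of a link in $Y$.

\begin{enumerate}[label=(F\arabic*),resume]
\item\label{F4} If classes $\gamma$ and $\gamma'$ in the two ends of a cobordism $W$ are homologous in $W$, then $F_W\circ A_\gamma\simeq A_{\gamma'}\circ F_W$. In particular, $F_W\circ A_\gamma\simeq0$ if $\gamma$ vanishes in $H_1(W)$ \cite[Section~12.2]{Z2}.
\item\label{F5} Let $(N,\Sigma)$ be a decorated cobordism from $\emptyset$ to a doubly-based unknot in $Y$, and let $\widehat\Sigma$ be $\Sigma$ capped off with a Seifert disk. For $\frs\in\mathrm{Spin}^c(N)$, the class $F_{N,\Sigma,\frs}(1)$ lies in $\mathit{HF}^-(Y,\frs|_Y)\otimes_{\F_2[\widehat U]}\cR$, where $\widehat U=UV$, and has Alexander grading
\[
\Delta=\tfrac12\bigl(\langle c_1(\frs),\widehat\Sigma\rangle-\widehat\Sigma\cdot\widehat\Sigma+\chi(\Sigma_\ws)-\chi(\Sigma_\zs)\bigr).
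\]
It equals $F_{N,\Gamma_\ws,\frs}(1)\otimes V^\Delta$ if $\Delta\ge0$, and $F_{N,\Gamma_\zs,\frs-\mathit{PD}[\Sigma]}(1)\otimes U^{-\Delta}$ if $\Delta\le0$. Here $\Gamma_\ws$ and $\Gamma_\zs$ are ribbon 1-skeleta of the two regions, and $F_{N,\Gamma}$ denotes a graph cobordism map. These maps obey the composition law, and agree with the Ozsv\'ath--Szab\'o maps when the graph is an arc. See \cite[Theorem~C]{Z1}, \cite[Theorem~1.4]{Z2}, and \cite[Lemma~5.1]{JZ}.
\end{enumerate}

\section{Link Floer homology and the fusion distance}\label{sec:floer}

\subsection{The effect of a fusion}

We first show that the cobordism maps see only the genus of the closed surface in a fusion. For spheres, this is Zemke's tubing argument~\cite{Z3}. Gujral and Levine~\cite{GL} proved a related result in Khovanov homology. Our proof adapts the treatment of stabilizations in \cite[Section~5.2]{JZ}. The additional difficulty is that the meridian of the closed surface survives in the homology of its complement, so we must control which homology actions occur.

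\begin{prop}\label{prop:fusion}
Let $S'$ be a fusion of $S$ with $T$. Let $S''$ be the connected sum of $S$ with an unknotted surface of genus $g(T)$, taken at the foot of the 1-handle. Identify $S'$ with $S''$ by a diffeomorphism that is the identity away from the new summand. Then $[S',\cA]=[S'',\cA]$ for every dividing set $\cA$.
\end{prop}

\begin{proof}
Let $N$ be a regular neighborhood of the union of $T$ and the 1-handle. It is the boundary connected sum of $T\times D^2$ with a small ball centered on $S$, and we form $S''$ inside this ball. Put $Y=\partial N$ and $W=B^4\setminus\Int N$. The surfaces $S'$ and $S''$ agree in $W$, and meet $Y$ in an unknot $J$. Write $\Sigma'=S'\cap N$ and $\Sigma''=S''\cap N$.

We may assume that $|\cA\cap J|=2$. Indeed, if $|\cA\cap J|\ge4$, apply the bypass relation along a subarc of $J$ containing three intersection points. After an isotopy, the other two dividing sets in the relation have two fewer intersections with $J$. If $\cA\cap J=\emptyset$, push a finger of $\cA$ across $J$. Both operations can be performed on $S'$ and $S''$ at once.

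Let $\frs$ be the restriction to $N$ of the unique $\mathrm{Spin}^c$ structure on $B^4$, and put $x'=F_{N,\Sigma',\frs}(1)$ and $x''=F_{N,\Sigma'',\frs}(1)$. Let
\[
G=\ker\bigl(H_1(Y)\to H_1(W)\bigr).
\]
By the composition law and~\ref{F4}, it suffices to show that
\begin{equation}\label{eq:goal}
x'-x''\in\sum_{\gamma\in G}\operatorname{im}A_\gamma.
\end{equation}
The Mayer--Vietoris sequence of $B^4$ gives $H_1(Y)\cong H_1(N)\oplus H_1(W)$, so $G$ maps onto $H_1(N)$.

We have $c_1(\frs)=0$. The intersection form of $N$ vanishes and $H^2(N)$ is torsion-free, so $\mathit{PD}[\Sigma']=\mathit{PD}[\Sigma'']=0$. Thus $x'$ and $x''$ have the same Alexander grading $\Delta$. We assume that $\Delta\ge0$; otherwise, exchange $\ws$ with $\zs$ and $U$ with $V$.

Let $\Gamma$ be a ribbon 1-skeleton of the $\ws$ region of $\Sigma'\cong\Sigma''$. It has two embeddings in $N$, and each meets $Y$ only at the basepoint $w$. Enlarge $\Gamma$ to a connected graph in the surface, and remove a short terminal segment at $w$. For either embedding, a regular neighborhood of the result is a 1-handlebody $H\subset\Int N$. A graph has a unique oriented 4-dimensional thickening, so the graph cobordism $(H,\Gamma\cap H)$ is the same in both cases.

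The module $\mathit{HF}^-(\partial H)$ is generated by $F_H(1)$ under the actions of $\widehat U$ and $H_1(\partial H)$. Hence
\[
F_{H,\Gamma\cap H}(1)=f(\widehat U)\,F_H(1)+\sum_iA_{\delta_i}(u_i),
\]
where the polynomial $f$ does not depend on the embedding. In $N\setminus\Int H$, the graph is a single arc. Since $H_1(N\setminus\Int H)\cong H_1(N)$, each $\delta_i$ is homologous there to some $\gamma_i\in G$. The composition law and~\ref{F4} now give
\[
F_{N,\Gamma,\frs}(1)=f(\widehat U)\,F_{N,\frs}(1)+\sum_iA_{\gamma_i}(y_i).
\]
The first term is the same for the two embeddings. By~\ref{F5}, this proves~\eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $S=S_1,\dots,S_\ell=S'$ be a sequence realizing $d$. By Proposition~\ref{prop:fusion} and~\ref{F1}, fusion with a surface of genus $h$ multiplies $\ts_{S_k,\zs}$ by $V^h$ and $\ts_{S_k,\ws}$ by $U^h$. So $V^{d-g(S_k)}\ts_{S_k,\zs}$ and $U^{d-g(S_k)}\ts_{S_k,\ws}$ do not depend on $k$. This is~\eqref{eq:main} for $i=0$.

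For the remaining values of $i$, we have $g<d$. We claim that every $S_k$ is $d$-independent, and argue by induction. If $g(S_k)<d$, in particular if $k=1$, this follows from~\ref{F3}. If $g(S_k)=d$, there are two cases. When $S_k$ is a fusion of $S_{k-1}$, it has the same classes as a stabilization of $S_{k-1}$ by Proposition~\ref{prop:fusion}, and we apply~\ref{F2}. Otherwise, $S_{k-1}$ is a fusion of $S_k$ with a sphere, and the two have the same classes for all dividing sets. This proves the claim.

For $0\le p\le d$, choose an arc $\cA$ on $S_k$ of type $(a,b)$ with $a\le p$ and $b\le d-p$, and set
\[
\theta_p(S_k)=U^{p-a}V^{d-p-b}[S_k,\cA].
\]
Such an arc exists because $g(S_k)\le d$, and the class does not depend on it by the claim. Suppose that $S_{k\pm1}$ is a fusion of $S_k$ with a surface of genus $h$. As $h\le d-a-b$, we can write $h=h_1+h_2$ with $0\le h_1\le p-a$ and $0\le h_2\le d-p-b$. Proposition~\ref{prop:fusion} and~\ref{F1} then give $\theta_p(S_{k\pm1})=\theta_p(S_k)$. Hence $\theta_p(S)=\theta_p(S')$. The cases $p=i$ and $p=d-i$ are the two equations in~\eqref{eq:main}.

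It remains to deduce the numerical bounds. The first equation with $i=0$ implies $\tau\le\nu\le d$, by \cite[proof of Proposition~6.8]{JZ}. Now let $g=g'$. Multiplication by $V^k$ identifies the complex $A_k^-$ that defines $V_k$ with the part of $\CFL^-(K)$ in Alexander grading $k$, so
\begin{equation}\label{eq:Vk}
V_k(S,S')=\min\{\,m\ge0:U^mV^{m+k-g}(\ts_{S,\zs}-\ts_{S',\zs})=0\,\}.
\end{equation}
By~\eqref{eq:main}, every monomial of degree at least $d-g$ annihilates this difference, so any $m$ with $2m+k\ge d$ will do. Finally, $\kappa(S,S')$ is the least $m\ge g$ such that $V^{m-g}(\ts_{S,\ws}-\ts_{S',\ws})$ vanishes in the homology of $\CFL^-(K)/U$. The second equation with $i=d-g$ gives $\kappa\le d$. \qed

\subsection{Proof of Theorem~\ref{thm:sharp}}

We use the construction of \cite[Lemma~10.8]{JZ}. Let $Q=-T_{n+1,n+2}\#T_{n+1,n+2}$. As $T_{n+1,n+2}$ has bridge number $n+1$, there are $n$ band moves that turn $Q$ into an unlink of $n+1$ components; see~\cite{JMZ}. Let $C_1$ be the product concordance of $Q$. Let $C_2$ consist of these band moves and $n$ deaths, followed by the same movie in reverse. Both contain a vertical arc $I\times\{q\}$. Removing its neighborhood gives slice disks $D_1$ and $D_2$ of $-Q\#Q$.

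Joining each death in $C_2$ to the corresponding birth by a tube gives the $n$ band moves followed by their inverses. This is also $C_1$ with $n$ tubes added. So all four distances are at most $n$, and $(U,V)^n$ annihilates $\ts_{D_1}-\ts_{D_2}$ by Theorem~\ref{thm:main}.

The connected sum formula and the trace formula \cite[Theorem~9.1]{JZ} identify $\cH(-Q\#Q)$ with the homotopy classes of endomorphisms of $\CFL^-(Q)$, and $\ts_{D_j}$ with the map induced by $C_j$. The first map is the identity. The second factors through the homology of the unknot, which is the torsion-free module $\cR$. So an element of $\cR$ that annihilates $\ts_{D_1}-\ts_{D_2}$ annihilates the torsion submodule of $\cH(Q)$. We show that no monomial of degree $n-1$ does so.

By~\cite{OS}, the complex $\CFL^-(T_{n+1,n+2})$ is homotopy equivalent to the staircase $C$ with generators $x_0,\dots,x_n$, $y_1,\dots,y_n$, and differential
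\[
\partial y_k=V^kx_{k-1}+U^{n+1-k}x_k.
\]
Define monomials by $m_0=U^{n(n+1)/2}$ and $U^{n+1-k}m_k=V^km_{k-1}$. The map $x_k\mapsto m_k$ makes $C$ a free resolution of the ideal $\mathfrak a=(m_0,\dots,m_n)$. Therefore $\cH(Q)=H_*(\Hom(C,C))$ contains the torsion module $\Ext^1_\cR(\mathfrak a,\mathfrak a)$.

For $1\le i\le n$, let $e_i\in\Ext^1_\cR(\mathfrak a,\mathfrak a)$ be represented by the map that sends $y_i$ to $m_{i-1}$ and the other $y_k$ to zero. Suppose that $U^{n-i}V^{i-1}e_i=0$. Then there are Laurent polynomials $q_k$ with $q_km_k\in\mathfrak a$ such that
\[
q_{k-1}=q_k\ \text{ for }k\ne i,\qquad q_{i-1}+q_i=U^{n-i}V^{-1}.
\]
Since $m_0$ is a power of $U$, the element $q_{i-1}=q_0$ contains no negative power of $V$. So $U^{n-i}V^{-1}$ occurs in $q_i$, and $U^{n-i}V^{-1}m_i$ lies in the monomial ideal $\mathfrak a$. But its $V$-exponent is less than that of every $m_k$ with $k\ge i$, and its $U$-exponent is less than that of every $m_k$ with $k<i$. This is a contradiction.

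The class $\ts_{D_1}-\ts_{D_2}$ is bihomogeneous, so its annihilator is a monomial ideal, and hence equals $(U,V)^n$. The values of $V_k$ follow from~\eqref{eq:Vk}, and those of the distances from Theorem~\ref{thm:main} and~\eqref{eq:compare}. Modulo $U$, the same factorization through the unknot shows that $\tau$ is at least the $V$-torsion order of $Q$, which is $n$; see \cite[Section~10.3]{JZ}. So $\tau=\nu=n$. \qed

\section{Signatures and locally flat surfaces}\label{sec:sig}

In this section and the next, surfaces are locally flat and may have transverse double points. They have normal bundles by \cite[Section~9.3]{FQ}. For a connected surface $S$ bounding $K$, let $c(S)$ be its genus plus half its number of double points. We define $\mtop(S,S')$ to be the minimum of $\max_kc(S_k)$ over sequences from $S$ to $S'$ whose steps are isotopies, stabilizations, finger moves, fusions with embedded closed surfaces, and their inverses.

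\subsection{The Alexander kernel}

Let $X_K$ and $E_S$ be the exteriors of $K$ and $S$. By Alexander duality, $H_1(E_S)=\Z$ and $H_2(E_S)=\Z^{2c(S)}$. Put $\Lambda=\F_3[s^{\pm1}]$, and define
\[
A_K=H_1(X_K;\Lambda),\qquad A_S=H_1(E_S;\Lambda),\qquad P(S)=\ker(A_K\to A_S).
\]
Let $\phi_S\colon\pi_1(E_S)\to A_S\rtimes\Z$ be the natural quotient map.

\begin{lem}\label{lem:monotone}
Suppose that $\Sigma'$ is obtained from a possibly disconnected surface $\Sigma$ by a change inside a ball $B$ that meets $\Sigma$ in trivial disks. Then there is a homomorphism $\pi_1(E_\Sigma)\to\pi_1(E_{\Sigma'})$ that commutes with the maps from $\pi_1(X_K)$. In particular, $P(S)\subseteq P(S')$ if $S'$ is obtained from $S$ by a stabilization or a finger move.
\end{lem}

\begin{proof}
The inclusion of $\partial B\setminus\Sigma$ in $B\setminus\Sigma$ is an isomorphism on $\pi_1$. By van Kampen's theorem, so is the inclusion of $B^4\setminus(\Sigma\cup\Int B)$ in $B^4\setminus\Sigma$. The former space also lies in $B^4\setminus\Sigma'$.
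\end{proof}

\begin{lem}\label{lem:proper}
If $A_K\cong(\Lambda/(s+1))^{2n}$ and $c(S)<n$, then $P(S)\ne A_K$.
\end{lem}

\begin{proof}
Write $E=E_S$, and use coefficients in the principal ideal domain $\Lambda'=\Lambda[(s-1)^{-1}]$. We have $\partial E=X_K\cup Z$, where $Z$ is obtained from the product of a punctured surface with a meridian by gluing pairs of boundary tori. The product and its boundary tori are $\Lambda'$-acyclic. Hence $H_1(\partial E)=A_K$ and $H_0(\partial E)=0$.

Suppose that $P(S)=A_K$. Then $H_2(E,\partial E)\to A_K$ is onto, and $H_1(E)\to H_1(E,\partial E)$ is an isomorphism. By duality and universal coefficients, the restriction of $H_2(E)\to H_2(E,\partial E)$ to the torsion submodules is conjugate to
\[
\Ext^1(H_1(E,\partial E),\Lambda')\to\Ext^1(H_1(E),\Lambda'),
\]
so it is an isomorphism too. Thus $A_K$ is a quotient of the free module $H_2(E,\partial E)/\mathrm{Tors}$. This has the same rank as $H_2(E)$, which is at most $\dim H_2(E;\F_3)=2c(S)$. But $A_K$ requires $2n$ generators.
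\end{proof}

\subsection{Von Neumann signatures}

We call a countable group $\Gamma$ \emph{admissible} if it has a normal elementary abelian 3-subgroup with free abelian quotient. The groups $A_S\rtimes\Z$ are admissible, and so is the product of two admissible groups. We need the following facts about the $\rho$-invariant of a closed 3-manifold $M$ with a homomorphism $\phi\colon\pi_1(M)\to\Gamma$.

\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} If $W$ is a compact topological 4-manifold and $\phi\colon\pi_1(W)\to\Gamma$, then $\rho(\partial W,\phi)=\sign^{(2)}_\Gamma W-\sign W$ \cite[Section~5]{COT}.
\item\label{R2} For fixed $M$, the numbers $|\rho(M,\phi)|$ are bounded independently of $\Gamma$ and $\phi$ \cite{CG}.
\item\label{R3} An admissible group is amenable and lies in Strebel's class $D(\F_3)$ \cite[Lemma~6.8]{CO}. For such a group, $b_2^{(2)}(W;\Gamma)\le\dim H_2(W;\F_3)$ \cite[Theorem~3.11]{Ch14}. Hence $|\rho(\partial W,\phi)|\le2\dim H_2(W;\F_3)$.
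\item\label{R4} Let $M_J$ be the $0$-surgery on a knot $J$. If $\phi$ is trivial, then $\rho(M_J,\phi)=0$. If its image has order three, then $\rho(M_J,\phi)=\frac23\sigma_J(e^{2\pi i/3})$, where $\sigma_J$ is the Levine--Tristram signature \cite[Lemma~8.7]{CO}.
\end{enumerate}

Let $R$ be a knot with a Seifert surface $F$, let $\eta_1\cup\dots\cup\eta_\ell$ be an unlink in $S^3$ disjoint from $F$, and fix integer \emph{weights} $\epsilon_1,\dots,\epsilon_\ell$. For $N\ge1$, let $J_k$ be the connected sum of $N\epsilon_k$ trefoils, where a negative multiple means mirror images. Let $K(N)$ be the result of tying the strands of $R$ through each $\eta_k$ into $J_k$. That is, we replace a neighborhood of $\eta_k$ by $X_{J_k}$, exchanging meridian and longitude.

The surface $F$ is a Seifert surface for $K(N)$ with the same Seifert form, so $A_{K(N)}=A_R$. We continue to write $\eta_k$ for its longitude, which is a meridian of $J_k$.

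\begin{prop}\label{prop:balance}
Fix $R$, the curves $\eta_k$, their weights, and an integer $n$. The following holds for all sufficiently large $N$. Let $S$ be a connected surface bounding $K(N)$, and let $T$ be either empty or a closed, connected, embedded surface disjoint from $S$, with $c(S)+g(T)<n$. Then every homomorphism $\phi$ from $\pi_1(E_{S\cup T})$ to an admissible group satisfies
\[
\sum_{k\,:\,\phi(\eta_k)\ne1}\epsilon_k=0.
\]
\end{prop}

\begin{proof}
The boundary of $E=E_{S\cup T}$ consists of $M=X_{K(N)}\cup Z$ and $T\times S^1$. As $H_2(E;\F_3)$ has dimension $2c(S)+2g(T)$, we get from~\ref{R3} that
\begin{equation}\label{eq:rho1}
|\rho(M,\phi)+\rho(T\times S^1,\phi)|<4n.
\end{equation}

The group $\pi_1(X_{J_k})$ is normally generated by $\eta_k$, which is null-homologous in $X_{K(N)}$. So $\phi$ maps it into the commutator subgroup of the target $\Gamma$, an elementary abelian 3-group. Its image is therefore generated by $\phi(\eta_k)$, has order one or three, and the longitude of $J_k$ maps trivially.

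We now use the standard satellite cobordism of \cite[Lemma~2.3]{CHL}. Let $M_0=X_R\cup Z$. Glue each $I\times M_{J_k}$ to $I\times M_0$, identifying the surgery solid torus in $\{1\}\times M_{J_k}$ with the neighborhood of $\eta_k$ in $\{1\}\times M_0$. The result is a cobordism from $M_0\sqcup\bigsqcup_kM_{J_k}$ to $M$. Its fundamental group is $\pi_1(M)$ modulo the longitudes of the $J_k$, so $\phi$ extends over it. On $M_{J_k}$, the extension factors through a retraction onto the core of the solid torus. By Mayer--Vietoris, the second homology of the cobordism, twisted or not, comes from its boundary. Both signatures vanish, so~\ref{R1} and~\ref{R4} give
\begin{equation}\label{eq:rho2}
|\rho(M,\phi)-\rho(M_0,\phi)|=\frac{4N}{3}\,\Bigl|\sum_{k\,:\,\phi(\eta_k)\ne1}\epsilon_k\Bigr|,
\end{equation}
since the trefoil has signature $-2$ at $e^{2\pi i/3}$.

The manifold $M_0$ is determined by $R$, the genus of $S$, and the numbers of positive and negative double points. So there are finitely many possibilities for $M_0$ and $T\times S^1$, independently of $N$. By~\ref{R2} and~\eqref{eq:rho1}, the left-hand side of~\eqref{eq:rho2} is bounded in terms of $R$ and $n$. The sum on the right is an integer, so it vanishes for large $N$.
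\end{proof}

Note that the restriction of $\phi$ to the commutator subgroup of $\pi_1(X_{K(N)})$ factors through $A_{K(N)}$. Hence, whether $\phi(\eta_k)=1$ depends only on the class of $\eta_k$ in that module.

\section{Examples}\label{sec:ex}

Let $R_n=\#^n9_{46}$, and let $F$ be the boundary connected sum of the standard genus one Seifert surfaces. It is a disk with $2n$ bands, whose cores $a_1,b_1,\dots,a_n,b_n$ satisfy $|a_i\cap b_j|=\delta_{ij}$. Both $\bigcup a_i$ and $\bigcup b_i$ are $0$-framed unlinks, and the Seifert matrix is a sum of blocks $\left(\begin{smallmatrix}0&1\\2&0\end{smallmatrix}\right)$. Modulo $3$, both $s-2$ and $2s-1$ are unit multiples of $s+1$. So
\[
A_{R_n}\cong(\Lambda/(s+1))^{2n}=\F_3^{2n},
\]
with a basis given by the meridians $\alpha_i$ and $\beta_i$ of the bands $a_i$ and $b_i$. Since $s$ acts by $-1$, every subspace is a submodule.

\subsection{Proof of Theorem~\ref{thm:top}}

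For $1\le i,j\le n$, choose disjoint balls $B_{ij}\cong D^2\times I$ in $S^3$, where $B_{ij}$ meets $F$ in one vertical segment of the band $a_i$ and one of the band $b_j$. In $B_{ij}$, take three horizontal disks at different heights. The first meets only the band $a_i$, the second only the band $b_j$, and the third both. Call their boundaries $\alpha_{ij}$, $\beta_{ij}$, and $\gamma_{ij}$, and give them weights $1$, $1$, and $-1$. Their classes in $A_{R_n}$ are $\pm\alpha_i$, $\pm\beta_j$, and $\pm\alpha_i\pm\beta_j$. Let $K=K(N)$, with $N$ as in Proposition~\ref{prop:balance}. It has genus $n$, as its Alexander polynomial has degree $2n$.

\smallskip
\emph{The disks.} Let $J$ be the sum of $N$ trefoils. Each horizontal disk meets $\bigcup a_i$ at most once, so the satellite operations only add local knots to this link. It becomes a split union of copies of $\#^n(J\#-J)$, still $0$-framed, and hence bounds disjoint smooth disks. Push $F$ into $B^4$ and compress it along these disks to get a slice disk $D$. In the same way, $\bigcup b_i$ gives a slice disk $D'$.

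The pushed-in surface is obtained from either disk by adding $n$ tubes, so all the distances are at most $n$. The resulting cobordism has $n$ 1-handles with belt circles $a_i$, and $n$ 2-handles attached along the $b_i$. These cancel, so it is diffeomorphic to $I\times D^2$.

Let $P_\alpha$ and $P_\beta$ be the spans of the $\alpha_i$ and of the $\beta_i$. A push-off of $a_i$ from $F$ represents $\pm\beta_i$, and it bounds a parallel copy of the compressing disk in $E_D$. Hence $P_\beta\subseteq P(D)$, and similarly $P_\alpha\subseteq P(D')$.

\smallskip
\emph{A dichotomy.} Let $\phi$ be as in Proposition~\ref{prop:balance}, and consider the contribution of $\alpha_{ij}$, $\beta_{ij}$, and $\gamma_{ij}$ to the sum. If $\phi$ kills both $\alpha_i$ and $\beta_j$, this is $0$. If it kills exactly one of them, it is $1-1=0$. If it kills neither, it is at least $1$. The total vanishes, so $\phi$ kills $\alpha_i$ or $\beta_j$ for every pair $(i,j)$. In other words,
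\begin{equation}\label{eq:dichotomy}
\phi\text{ kills }P_\alpha\quad\text{or}\quad\phi\text{ kills }P_\beta.
\end{equation}
Suppose that $c(S)<n$. Applying~\eqref{eq:dichotomy} to $\phi_S$, we see that $P(S)$ contains $P_\alpha$ or $P_\beta$. By Lemma~\ref{lem:proper}, it contains exactly one of them, which we call the \emph{side} of $S$.

\smallskip
\emph{Invariance of the side.} Consider a move from $S$ to $S'$, where $c(S)$ and $c(S')$ are less than $n$. An isotopy preserves the side, and so does a stabilization or a finger move, by Lemma~\ref{lem:monotone}.

Suppose that $S'$ is a fusion of $S$ with $T$. The group $\pi_1(E_{S\cup T})$ maps to $\pi_1(E_S)$ by inclusion, and to $\pi_1(E_{S'})$ by Lemma~\ref{lem:monotone}. Composing with $\phi_S$ and $\phi_{S'}$ gives a homomorphism
\[
\pi_1(E_{S\cup T})\to(A_S\rtimes\Z)\times(A_{S'}\rtimes\Z)
\]
to an admissible group, whose kernel on $A_K$ is $P(S)\cap P(S')$. Since $c(S)+g(T)=c(S')<n$, this kernel contains $P_\alpha$ or $P_\beta$ by~\eqref{eq:dichotomy}. So $S$ and $S'$ have the same side.

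The disks $D$ and $D'$ have different sides, and therefore $\mtop(D,D')\ge n$. \qed

\subsection{Proof of Theorem~\ref{thm:spun}}

Write $A=A_{R_n}$, and list its nonzero elements as $v_1,\dots,v_\ell$. Represent them by curves $\eta_1,\dots,\eta_\ell$ in $S^3\setminus F$. After crossing changes among these curves, they form an unlink in $S^3$. Give $\eta_k$ weight $2^k$, and let $K=K(N)$.

The knot $-K\#K$ arises in the same way from $-R_n\#R_n$, where the mirror image of $\eta_k$ has weight $-2^k$. Its module is $A\oplus A$, of dimension $4n$. Choose $N$ so that Proposition~\ref{prop:balance} applies to surfaces $S$ bounding $-K\#K$ with $c(S)<2n$.

Let $S$ be such a surface, and let $\chi=(\chi_1,\chi_2)$ be a linear functional on $A\oplus A$ that vanishes on $P(S)$. Let $\bar A$ be the quotient of $A_S$ by the image of $\ker\chi$. The homomorphism $\pi_1(E_S)\to\bar A\rtimes\Z$ has kernel exactly $\ker\chi$ on $A\oplus A$. By Proposition~\ref{prop:balance},
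\[
\sum_{\chi_1(v_k)\ne0}2^k=\sum_{\chi_2(v_k)\ne0}2^k.
\]
So $\ker\chi_1=\ker\chi_2$, and $\chi_2=\pm\chi_1$ because the field is $\F_3$.

Thus the annihilator $P(S)^\perp$ lies in the union of the two subspaces $\Delta_\pm=\{(\chi_1,\pm\chi_1)\}$, and hence in one of them. It is nonzero by Lemma~\ref{lem:proper}, and $\Delta_+\cap\Delta_-=0$, so the sign is determined by $S$. By Lemma~\ref{lem:monotone}, the sign is preserved by stabilizations and finger moves between surfaces with $c<2n$.

It remains to compute it for the three disks. For an automorphism $\varphi$ of $(S^3,K)$ that fixes a ball centered on $K$, the disk $D_{K,\varphi}\subset I\times B^3$ is the trace of the knotted arc under an isotopy from the identity to $\varphi$. Its exterior is $I\times X_K$, with the two ends identified with $X_K$ by the identity and by $\varphi^{-1}$. So $P(D_{K,\varphi})$ is the kernel of
\[
A\oplus A\to A,\qquad(u,v)\mapsto u+\varphi_*^{-1}(v),
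\]
where $\varphi_*$ is computed with a basepoint in the fixed ball.

The automorphisms $r$ and $t$ are Dehn twists along a boundary-parallel torus, in the longitudinal and meridional directions \cite[Definition~2.3]{JZ}. They act on $\pi_1(X_K)$ as conjugation by a longitude and by a meridian. Hence $r_*=1$ and $t_*=s^{\pm1}=-1$ on $A$. So $P^\perp$ is $\Delta_+$ for $D_{K,\mathrm{id}}$ and $D_{K,r}$, and $\Delta_-$ for $D_{K,t}$. Both distances are therefore at least $2n$. \qed

\begin{rem}\label{rem:error}
The proof of \cite[Proposition~2.21]{JZ} connects $D_{K,r}$ to a genus one surface $S_\emptyset$. In its movie, a copy of $K$ splits off along a band, rotates rigidly in a ball, and is reattached. The last step identifies $S_\emptyset$ with a stabilization of $D_{K,t}$. However, such a rotation acts trivially on the fundamental group, so $P(S_\emptyset)=\{(u,-u)\}$. By Lemma~\ref{lem:monotone}, the kernel of any stabilization of $D_{K,t}$ contains $\{(u,u)\}$. So this step fails for the knots above.
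\end{rem}

\section{The 0-cobordism classes of 2-knots}

In this section, we put $\Lambda_\Z=\Z[s^{\pm1}]$. For an oriented link $L$ of 2-spheres in $S^4$, let
\[
M(L)=H_1(S^4\setminus L,\ast;\Lambda_\Z),
\]
where every meridian acts by $s$. This module is presented by the Fox matrix of any presentation of the link group.

\begin{lem}\label{lem:rank}
If $L$ has $m$ components, then $M(L)$ has rank $m$.
\end{lem}

\begin{proof}
By Alexander duality, $H_i(S^4\setminus L,\ast;\Q)$ has dimension $0$, $m$, and $0$ for $i=0$, $1$, and $2$. Over the local ring $\Q[s]_{(s-1)}$, the twisted chain complex is homotopy equivalent to a minimal free complex, which has these ranks in degrees $0$, $1$, and $2$.
\end{proof}

\begin{prop}\label{prop:ext}
The isomorphism class of $\Ext^2_{\Lambda_\Z}(M(L),\Lambda_\Z)$ is invariant under $0$-cobordism.
\end{prop}

\begin{proof}
As in Section~\ref{sec:fusion}, we may pass the critical points one at a time, and by symmetry it suffices to consider indices $0$ and $1$. The birth of a split unknotted sphere adds a free summand to $M(L)$, which does not change $\Ext^2$.

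Since the levels have genus zero, a tube must join two different components. It adds one relation to the link group, which identifies two meridians. So the new link $L'$ satisfies $M(L')=M(L)/\Lambda_\Z\gamma$ for some $\gamma\in M(L)$. The rank drops by Lemma~\ref{lem:rank}, so $\gamma$ is not torsion, and there is an exact sequence
\[
0\to\Lambda_\Z\to M(L)\to M(L')\to0.
\]
As $\Lambda_\Z$ is free, the long exact sequence shows that $M(L)$ and $M(L')$ have the same $\Ext^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kirby}]
If $L$ is a 2-knot, then $M(L)$ is the direct sum of $\Lambda_\Z$ and the Alexander module of $L$. The latter is additive under connected sum, and hence so is the invariant of Proposition~\ref{prop:ext}.

By Zeeman~\cite{Zee}, the 2-twist spin of $T_{2,p}$ is fibered. Its fiber is the punctured double branched cover of $T_{2,p}$, and its monodromy is the covering involution. So its Alexander module is $\Lambda_\Z/(p,s+1)$. The Koszul resolution shows that $\Ext^2$ of this module is again $\Lambda_\Z/(p,s+1)$, which has order $p$. For a connected sum of such knots, the order of the invariant is the product of the primes involved, and this determines the summands.
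\end{proof}

\begin{rem}
Let $D$ be the standard disk for the unknot, and let $D'$ be its connected sum with the 2-twist-spun trefoil. Then $\mst(D,D')=0$, while $\mmel(D,D')\ge1$ by Theorem~\ref{thm:kirby}. So the inequality $\mcob\le\mst$ mentioned in \cite[Section~1.1]{JZ} requires stabilizations to be restricted to tubes. The fusion distance is a common lower bound for the two without this restriction.
\end{rem}

\end{document}
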